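\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\P{{\mathbf P}}
\def\F{{\mathcal F}}
\def\B{{\mathcal B}}
\def\a{{\mathbf a}}
\def\size{\operatorname{size}}
\def\dist{\operatorname{dist}}
\def\Prob{\operatorname{Prob}}

\begin{document}
\title{Multilinear singular operators with rank beyond $n/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $L^p$ bounds for $n$-linear forms on $\R$ whose multiplier is singular along, and invariant under, a generic rational subspace of dimension $k\le 2n/3-1$. The main new case is $k>n/2$, where the usual wave packet model sum diverges already at a single scale. The proof combines the notion of true complexity with an entropy estimate for sums of randomly chosen frequencies.
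\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $n\ge3$ and put $\Gamma:=\{\xi\in\R^n:\xi_1+\dots+\xi_n=0\}$. To a bounded function $M$ on $\Gamma$ we attach the form
$$\Lambda(f_1,\dots,f_n):=\int_\Gamma M(\xi)\widehat{f_1}(\xi_1)\cdots\widehat{f_n}(\xi_n)\,d\xi$$
and the operator $T$ defined by $\Lambda(f_1,\dots,f_n)=\int T(f_1,\dots,f_{n-1})f_n$. Our main result is the following.

\begin{theorem}\label{main}
Let $\Gamma'$ be a generic rational subspace of $\Gamma$ of dimension
\begin{equation}\label{rank}
k\le \frac{2n}{3}-1.
\end{equation}
Suppose that
\begin{equation}\label{symbol}
|\partial^\alpha M(\xi)|\lesssim\dist(\xi,\Gamma')^{-|\alpha|},\qquad M(\xi+\xi')=M(\xi)\ \text{ for }\xi'\in\Gamma',
\end{equation}
for all $\alpha$ up to a sufficiently large order. Then
$$T:L^{p_1}\times\dots\times L^{p_{n-1}}\to L^{p_n'}$$
whenever $6<p_j<\infty$ for all $j$ and $\frac1{p_1}+\dots+\frac1{p_n}=1$.
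\end{theorem}

Such exponents exist for $n\ge7$. The first case with $k>n/2$ is $n=9$, $k=5$.

Let us say what generic means. Put $D:=n-k$, so that \eqref{rank} reads
\begin{equation}\label{rank2}
n\le 3(D-1).
\end{equation}
Since $\Gamma'$ is rational, there are linear forms $L_j(x,t)=x+l_j(t)$ on $\R\times\R^{D-1}$, with integer coefficients, such that $\Gamma'=\{\xi:\sum_j\xi_jL_j=0\}$. We need two conditions.
\begin{itemize}
\item[(N1)] Any $D$ of the forms $L_j$ are linearly independent.
\item[(N2)] The quadratic forms $L_1^2,\dots,L_n^2$ are linearly independent.
\end{itemize}
The first says that $\Gamma'$ is a graph over any $k$ coordinates. The second says that $\Lambda$ has no quadratic modulation symmetry. In the terminology of Gowers and Wolf \cite{GW}, the system $(L_j)$ has \emph{true complexity} one.

\begin{theorem}\label{precise}
The conclusion of Theorem \ref{main} holds for every rational $\Gamma'$ satisfying \eqref{rank}, (N1) and (N2).
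\end{theorem}

Both conditions are Zariski open. They hold for
$$L_j=x+\sum_{s=1}^{D-1}j^{2^s-1}t_s,\qquad 1\le j\le n.$$
Indeed, generalized Vandermonde matrices with distinct positive nodes are invertible, and the numbers $2^s+2^{s'}$, $0\le s\le s'<D$, take $D(D+1)/2\ge3(D-1)$ distinct values. Thus Theorem \ref{precise} implies Theorem \ref{main}.

The number $k$ is called the \emph{rank}. The bilinear Hilbert transform of Lacey and Thiele \cite{LT} has $n=3$, $k=1$. For $k<n/2$ our theorem is contained in that of Muscalu, Tao and Thiele \cite{MTT}, which requires only (N1) and the first half of \eqref{symbol}. Demeter, Pramanik and Thiele \cite{DPT} studied functions on $\R^d$ and fractional ranks $k/d<n/2$. Zhang \cite{Z} enlarged their range of exponents and corrected their non-degeneracy condition for ranks close to $n/2$. Some degenerate subspaces are treated in \cite{V}.

The two best known operators of rank exactly $n/2$, the trilinear and the triangular Hilbert transforms, were recently shown to be bounded in \cite{O1} and \cite{O2}; see also \cite{Hu}. In higher rank there are bounds for forms with cubical structure \cite{DT}, which are degenerate, and bounds for truncated forms which grow with the number of scales \cite{Tao,DKT}. We know of no earlier $L^p$ bound for a subspace that satisfies (N1) and has $k>n/2$.

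The multipliers in \eqref{symbol} are those of the form $\mathfrak m(\sum_j\xi_jl_j)$, with $\mathfrak m$ a Mikhlin multiplier on $\R^{D-1}$. So Theorem \ref{precise} can be restated in terms of kernels.

\begin{theorem}\label{kernel}
Let the forms $x+l_j(t)$ have rational coefficients and satisfy \eqref{rank2}, (N1) and (N2). Let $K$ be a Calder\'on--Zygmund kernel on $\R^{D-1}$ whose Fourier transform is a Mikhlin multiplier of sufficiently high order. Then, for $p_j$ as in Theorem \ref{main},
$$\Big|\int_\R\int_{\R^{D-1}}\prod_{j=1}^nf_j(x+l_j(t))K(t)\,dt\,dx\Big|\lesssim\prod_{j=1}^n\|f_j\|_{p_j}.$$
\end{theorem}

For example, the form
$$\int_\R\int_{\R^3}\prod_{j=1}^9f_j(x+jt_1+j^3t_2+j^7t_3)K(t)\,dt\,dx,$$
which has rank $5>9/2$, is bounded on $L^9\times\dots\times L^9$.

The barrier at $n/2$ is explained in \cite[Section 4.1]{DPT}. Time-frequency analysis puts absolute values on all wave packet coefficients. If each $f_j$ is locally a bounded function with $N$ consecutive Fourier coefficients of modulus $N^{-1/2}$, such as a Rudin--Shapiro polynomial, then one scale contributes about $N^{k-n/2}$ to the resulting sum. So for $k>n/2$ we have to keep the cancellation inside each scale. Under (N2), a theorem of Manners \cite{M} gives a gain $N^{-c}$ at each scale. However, $c$ is very small, while $N$ frequencies can interact at about $N$ different scales.

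Our main task is therefore to sum over the scales with almost no loss. For this we compare each frequency with the sum of many other, randomly chosen, frequencies. An entropy bound shows that at a typical scale only a small proportion of the frequencies, the \emph{light} ones, are affected. The Hoeffding decomposition then shows that, up to a summable error, each scale contributes only through terms with two light functions. To those terms we apply Manners' theorem. The logarithmic dependence on the number of frequencies is in the spirit of Bourgain's multi-frequency lemma \cite{B}. The gain from the Hoeffding decomposition of a function of a long sum is the mechanism behind the monotonicity of entropy in \cite{ABBN,MB}.

The restriction \eqref{rank} appears because we split the functions into three linearly independent blocks. Condition (N2) can hold for $k$ up to about $n-\sqrt{2n}$, and we do not reach that range. Nor do we treat irrational subspaces, or forms with quadratic symmetries such as the multilinear Hilbert transforms.

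In Section \ref{sec:disc} we reduce matters to a model sum. In Section \ref{sec:trees} the standard tree selection is turned into a statement about the wave packets above a single point. Section \ref{sec:count} contains the new argument, and Section \ref{sec:end} concludes the proof. In view of \cite{MTT} we assume $k\ge n/2$ and $n\ge7$ from now on. In particular $D\ge4$.

\section{Discretization}\label{sec:disc}

We write $e(x):=e^{2\pi ix}$, $\T:=\R/\Z$ and $\mathbf 1:=(1,0,\dots,0)\in\R^D$, so that $L_j(\mathbf 1)=1$. Frequencies on $\T^D$ are regarded as linear forms with integer coefficients. We put $M_qf:=(\mathcal M|f|^q)^{1/q}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Implicit constants may depend on the $L_j$, on the exponents and on the constants in \eqref{symbol}.

\begin{lemma}\label{blocks}
There are $c_1>0$ and a finite list of data, each consisting of a partition $\{1,\dots,n\}=B_1\cup B_2\cup B_3$ and vectors $v_1,v_2,v_3\in\Z^D$, with the following properties.
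\begin{itemize}
\item[(i)] The forms $L_j$, $j\in B_a$, are linearly independent, and $L_j(v_a)=0$ if and only if $j\in B_a$.
\item[(ii)] If $\delta$ is a linear form with $|\delta(\mathbf 1)|\le c_1|\delta|$, then for some datum in the list $|\delta(v_a)|\ge c_1|\delta|$ for $a=1,2,3$.
\end{itemize}
\end{lemma}

\begin{proof}
By compactness it suffices to find, for each $\delta\ne0$ with $\delta(\mathbf 1)=0$, a datum satisfying (i) and $\delta(v_a)\neq0$ for all $a$. For a set $J$ of indices let $\operatorname{rk}J$ be the rank of $(L_j)_{j\in J}$ modulo $\delta$. No $L_j$ is a multiple of $\delta$, so single indices have rank one. By (N1), $\operatorname{rk}J\ge|J|-1$ if $|J|\le D$, and $\operatorname{rk}J=D-1$ if $|J|\ge D$. Together with \eqref{rank2} this gives $|J|\le3\operatorname{rk}J$ for all $J$. By the matroid partition theorem \cite{E}, this is the condition under which the indices can be split into three sets $B_a$ that are independent modulo $\delta$.

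Now $|B_a|\le D-1$. The span of $(L_j)_{j\in B_a}$ does not contain $\delta$, and by (N1) it contains no other $L_j$. Hence its annihilator contains an integer vector $v_a$ on which $\delta$ and all the other $L_j$ are nonzero.
\end{proof}

We call the $B_a$ \emph{blocks}. They are nonempty since $n\ge2D$. Let $R$ be the largest value of $3\sum_j|L_j(v_a)|$ over the list, and let $C_0$ be a large constant.

It is enough to bound $\Lambda$ when $\widehat{f_j}\in C_c^\infty$. Decompose $\mathfrak m(\eta)=\sum_{\ell\in2^\Z}\mathfrak m_\ell(\ell\eta)$, with $\mathfrak m_\ell$ uniformly smooth and supported in $C_0\le|\eta|\le4C_0$. Then
$$\Lambda(f_1,\dots,f_n)=\sum_\ell\iint K_\ell(t)\prod_jf_j(x+\ell\,l_j(t))\,dx\,dt,$$
where $|K_\ell(t)|\lesssim(1+|t|)^{-N}$ for a large $N$. Fix a Schwartz function $\psi$ with $\widehat\psi$ supported in $[-1,1]$ and $\sum_{m\in\Z}\widehat\psi(\xi-m)=1$. Let $\pi_{\ell,m}$ be the operator with multiplier $\widehat\psi(\ell\xi-m)$, and in the term of scale $\ell$ write $f_j=\sum_{m_j}\pi_{\ell,m_j}f_j$.

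A tuple $(m_j)$ contributes only if $\delta:=\sum_jm_jL_j$ is within $O(1)$ of a form $(0,\eta)$ with $C_0\le|\eta|\le4C_0$. So $\delta$ lies in a fixed finite set $\mathcal D$. If $C_0$ is large, then for each $\delta\in\mathcal D$ Lemma \ref{blocks} provides a datum with
\begin{equation}\label{far}
|\delta(v_a)|\ge2R+3,\qquad a=1,2,3.
\end{equation}

For a dyadic interval $I$ with left endpoint $x_I$, and a fixed shift $y\in\R$, put
$$f_{I,m}:=\pi_{|I|,m}f(x_I+y|I|),\qquad g_I(z):=\sum_{m\in\Z}f_{I,m}\,e(mz).$$
The function $g_I$ is the periodization of $f(x_I+(y+z)|I|)\psi(-z)$. Hence
\begin{equation}\label{local}
\|g_I\|_{L^q(\T)}\lesssim(1+|y|)\inf_IM_qf .
\end{equation}
For functions $h_j$ on $\T$ define
\begin{equation}\label{torus}
\Lambda_\delta(h_1,\dots,h_n):=\int_{\T^D}e(-\delta(z))\prod_jh_j(L_jz)\,dz=\sum_{\sum m_jL_j=\delta}\ \prod_j\widehat{h_j}(m_j).
\end{equation}
We use the second expression only for trigonometric polynomials. Given $y\in\R^n$, let $g_{j,I}$ be formed from $f_j$ with the shift $y_j$, and set $\Delta_I:=\Lambda_\delta(g_{1,I},\dots,g_{n,I})$.

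At scale $\ell$ write $x=x_I+u\ell$ with $|I|=\ell$ and $0\le u<1$. We obtain
$$|\Lambda(f_1,\dots,f_n)|\lesssim\sum_{\delta\in\mathcal D}\int(1+|t|)^{-N}\int_0^1\sum_I|I||\Delta_I|\,du\,dt,$$
where $y_j=u+l_j(t)$. So Theorem \ref{precise} follows from the case $p=1$ of the next result.

\begin{theorem}\label{model}
Let $\delta\in\mathcal D$, $6<p_j<\infty$ and $\frac1p=\sum_j\frac1{p_j}$. There is $N_1$, depending only on $n$, such that for every finite family $\mathcal I$ of dyadic intervals
$$\Big\|\sum_{I\in\mathcal I}|\Delta_I|1_I\Big\|_p\lesssim(1+|y|)^{N_1}\prod_j\|f_j\|_{p_j}.$$
\end{theorem}

Note that the absolute value stands outside the sum over frequencies.

\section{Trees}\label{sec:trees}

We first describe what the coefficients $f_{I,m}$ look like above a typical point. Fix $0<\epsilon<1$ and $W\ge4$. A pair $(\ell,m)\in2^\Z\times\Z$ is \emph{close} to $\xi\in\R$ if $|m-\ell\xi|\le3$.

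\begin{definition}\label{organized}
A finitely supported array $\a(\ell,m)$ is \emph{organized} if each pair in its support can be assigned a \emph{level} $\mu\in\{0,1,2,\dots\}$, and there are sets $\Xi_\mu\subset\R$ with $|\Xi_\mu|\le2^{(2+\epsilon)\mu}$, such that for each $\mu$:
\begin{itemize}
\item[(O1)] $|\a|\le2^{-\mu}$ on the pairs of level $\mu$;
\item[(O2)] the sum of $|\a|^2$ over the pairs of level $\mu$ which are not close to any point of $\Xi_\mu$ is at most $2^{\epsilon\mu}$;
\item[(O3)] for every $\xi\in\R$, the sum of $|\a|^2$ over the pairs of level $\mu$ with $3<|m-\ell\xi|\le W$ is at most $2^{-\mu}$.
\end{itemize}
\end{definition}

A \emph{tile} is a pair $(I,m)$ with $I$ dyadic and $m\in\Z$. The number $|I|^{1/2}f_{I,m}$ is the inner product of $f$ with an $L^2$ normalized wave packet adapted to $I$, with Fourier support in $|I|^{-1}[m-1,m+1]$. Only a fixed order of decay of these packets is needed. So the shift $y$ costs a fixed power of $1+|y|$, which we remove by dividing all coefficients by that power.

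A \emph{top} is a pair $(J,\xi)$ with $J$ dyadic and $\xi\in\R$. Its \emph{tree} consists of the tiles with $I\subset J$ and $|m-|I|\xi|\le W+1$. Such a tile is \emph{lacunary} for the top if $|m-|I|\xi|\ge2$. For a set $\P$ of tiles,
$$\size(\P):=\sup_{(J,\xi)}\Big(\frac1{|J|}\sum|I||f_{I,m}|^2\Big)^{1/2},$$
where the sum is over the lacunary tiles of the tree that belong to $\P$. In particular $|f_{I,m}|\le\size(\P)$ on $\P$.

The following is the standard tree selection lemma; see \cite[Lemma 7.7]{MTT} and \cite[Lemmas 3.5, 3.7 and Proposition 3.8]{DPT}.

\begin{lemma}\label{selection}
Let $2<p<\infty$, and let $\P$ be a finite set of tiles, each with $f_{I,m}\neq0$ and $\inf_IM_2f\le1$. Then $\P$ can be partitioned into sets $\P_\mu$, $\mu\ge0$, such that $\size(\P_\mu)\lesssim2^{-\mu}$ and $\P_\mu$ is covered by the trees of a family $\F_\mu$ of tops. The counting function $N_\mu:=\sum_{(J,\xi)\in\F_\mu}1_J$ satisfies
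$$\|N_\mu\|_t\lesssim_t2^{2\mu}\big(2^{p\mu}\|f\|_p^p\big)^{1/t},\qquad1\le t<\infty.$$
\end{lemma}

We recall how the selection is run with the present conventions. It suffices to treat tiles for which $\log_2|I|$ and $m$ lie in fixed residue classes modulo a large integer depending on $W$. Initially the size is $O(1)$. Suppose it is at most $s$. Among the tops for which the tiles of the tree with $m-|I|\xi\ge2$ satisfy $\sum|I||f_{I,m}|^2\ge s^2|J|/8$, choose one with $\xi$ maximal and remove its whole tree. Repeat as long as possible, and then do the same with the opposite sign. What remains has size at most $s/2$.

In each of the two stages the selected half-trees are strongly disjoint. The localized Bessel inequality for such trees gives $\sum_{J\subset J_0}|J|\lesssim s^{-2}|J_0|$ for every dyadic $J_0$. Also, all selected $J$ lie in $\{M_2f\gtrsim s\}$. The bound for $N_\mu$ then follows from the John--Nirenberg inequality.

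\begin{proposition}\label{pointwise}
Let $2<p<\infty$, let $\widehat f$ have compact support, and let $\mathcal I$ be a finite family of dyadic intervals. There is a constant $C=C(p,\epsilon,W)$ such that, for all $x$ outside a set of measure at most $C\|f\|_p^p$, the array
$$\a(|I|,m):=C^{-1}f_{I,m},\qquad x\in I\in\mathcal I,\ m\in\Z,$$
is organized.
\end{proposition}

\begin{proof}
Apply Lemma \ref{selection} to the tiles with $I\in\mathcal I$, $f_{I,m}\ne0$ and $\inf_IM_2f\le1$. For $(J,\xi)\in\F_\mu$ let $S_{J,\xi}^2:=\sum|f_{I,m}|^21_I$, summed over all tiles of $\P_\mu$ that are lacunary tiles of the tree of $(J,\xi)$. The size bound and the John--Nirenberg inequality give $\|S_{J,\xi}\|_t^t\lesssim_t2^{-\mu t}|J|$. Moreover $\sum_{\F_\mu}|J|\lesssim2^{(2+p)\mu}\|f\|_p^p$.

We use Chebyshev's inequality with $t$ large in terms of $p$ and $\epsilon$, and sum over $\mu$. Outside a set of measure $O(\|f\|_p^p)$ we then have $M_2f(x)\le1$ and
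$$N_\mu(x)\le2^{(2+\epsilon/2)\mu},\qquad S_{J,\xi}(x)\le2^{-(1-\epsilon/4)\mu}$$
for all $\mu$ and all $(J,\xi)\in\F_\mu$. Fix such an $x$. Give the tiles of $\P_\mu$ level $\mu$, and let $\Xi_\mu$ consist of the frequencies of the tops in $\F_\mu$ with $x\in J$. Property (O1) follows from the size bound. A tile counted in (O2) is lacunary for one of these tops, which gives (O2).

For (O3) fix $\xi$. Among the tiles in the sum take one with the longest interval $I_0$. It lies in the tree of some $(J,\xi')\in\F_\mu$, and $|I_0||\xi-\xi'|\le2W+1$. Every tile in the sum with $|I|\le|I_0|/(2W+1)$ is therefore a lacunary tile of this tree. There are only $O_W(1)$ other tiles. The sum is at most $S_{J,\xi'}(x)^2+O_W(2^{-2\mu})\lesssim2^{-\mu}$.
\end{proof}

\section{Counting scales}\label{sec:count}

Fix $\delta\in\mathcal D$ and a datum satisfying \eqref{far}. This section is devoted to the following estimate, in which the spatial variable no longer appears.

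\begin{theorem}\label{core}
Let $6<q<\infty$. There are $\epsilon$ and $W$ with the following property. For finitely many $\ell\in2^\Z$, let $g_{1,\ell},\dots,g_{n,\ell}$ be trigonometric polynomials with $\|g_{j,\ell}\|_q\le1$. Suppose that for each $j$ the array $\widehat{g_{j,\ell}}(m)$ is organized. Then
$$\sum_\ell|\Delta_\ell|\lesssim1,\qquad\text{where }\Delta_\ell:=\Lambda_\delta(g_{1,\ell},\dots,g_{n,\ell}).$$
\end{theorem}

\subsection{Single scale estimates}

By (N1), any $D$ of the forms $L_j$ define a measure preserving map of $\T^D$. Interpolation gives
\begin{equation}\label{BL}
|\Lambda_\delta(h_1,\dots,h_n)|\le\prod_j\|h_j\|_{s_j}\quad\text{if }1\le s_j\le\infty,\ \sum_j\frac1{s_j}\le D.
\end{equation}

We use (N2) only through the following case of \cite[Theorem 1.1.5]{M}. Suppose that the tensor squares of $n$ integer linear forms $L_j$, with $L_j(\mathbf 1)=1$, are linearly independent modulo a prime $P$. Then for functions $h_j$ on $\Z/P\Z$ bounded by one, and every $i$, the average of $\prod_jh_j(L_jz)$ has modulus at most $\|h_i\|_{U^2}^{c}$. The exponent $c>0$ depends only on $n$ and on the size of the coefficients.

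By (N2) this applies to all large $P$. Passing to the limit in Riemann sums gives the same inequality for continuous functions on $\T$, and Fej\'er means extend it to bounded functions. Now $\|h\|_{U^2}^4=\sum|\widehat h|^4$, and $\delta$ is an integer combination of the $L_j$, so it can be absorbed by modulating the $h_j$. Thus
\begin{equation}\label{manners}
|\Lambda_\delta(h_1,\dots,h_n)|\le\min_i\|\widehat{h_i}\|_\infty^{c/2}\qquad\text{if all }|h_j|\le1.
\end{equation}

We need a version for unbounded functions. The proof inserts a dual function into the form, a device we borrow from \cite{M,PP}.

\begin{lemma}\label{unbounded}
There is $c_0>0$ such that $|\Lambda_\delta(h_1,\dots,h_n)|\lesssim\min_i\|\widehat{h_i}\|_\infty^{c_0}$ whenever $\|h_j\|_2\le1$ for all $j$ and $\|h_j\|_6\le1$ for all but at most four $j$.
\end{lemma}

\begin{proof}
Choose $s_j\in\{2,6\}$, at most four of them equal to $2$, with $\|h_j\|_{s_j}\le1$. By \eqref{rank2}, $\sum1/s_j\le2+(n-4)/6<D$. So there is $1<\beta\le2$ with $\sum\beta/s_j\le D$. The part of $h_j$ where $|h_j|>\tau$ has $L^{s_j/\beta}$ norm at most $\tau^{1-\beta}$.

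Fix $i$ and suppose $\eta:=|\Lambda_\delta(h)|>0$. Cut off each $h_j$, $j\ne i$, at height $\tau=(2n/\eta)^{1/(\beta-1)}$ and divide it by $\tau$. By \eqref{BL}, the form is then still $\gtrsim\eta^{O(1)}$ in modulus. So we may assume that $|h_j|\le1$ for $j\ne i$.

We claim that any $h_j$ with $j\ne i$ can be replaced by a character, again keeping the form $\gtrsim\eta^{O(1)}$. Write the form as $\int h_j\Phi$, with $\Phi$ independent of $h_j$. By \eqref{BL}, $|\Phi|\le\|h_i\|_1\le1$. Putting $\overline\Phi$ in the place of $h_j$ gives the value $\|\Phi\|_2^2\ge\eta^2$. The part of $h_i$ where $|h_i|>2\eta^{-2}$ has $L^1$ norm at most $\eta^2/2$, so it contributes at most $\eta^2/2$ to this value. Apply \eqref{manners} to the remaining part, with the gain taken from $\overline\Phi$. We get $\|\widehat\Phi\|_\infty\gtrsim\eta^{O(1)}$, which is the claim.

After $n-1$ such steps all functions except $h_i$ are characters, and the form is at most $\|\widehat{h_i}\|_\infty$.
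\end{proof}

The next lemma lets us restrict \eqref{torus} to polynomially many frequencies. Choose positive integers $A_1<\dots<A_n$ with $c_0A_t\ge1+2n(A_1+\dots+A_{t-1})$, and let $A:=2n(A_1+\dots+A_n)$.

\begin{lemma}\label{truncation}
Let $h_j$ be trigonometric polynomials with $\|h_j\|_2\le1$ for all $j$ and $\|h_j\|_6\le1$ for all but at most three $j$. Let $\mu\ge0$ and let $j_1,\dots,j_s$ be distinct indices. Define \emph{admissible} tuples recursively, starting from the empty tuple: for each admissible $(m_{j_1},\dots,m_{j_{t-1}})$ prescribe a set of at most $2^{2(A_1+\dots+A_t)\mu}$ admissible values of $m_{j_t}$, outside of which $|\widehat{h_{j_t}}|\le2^{-A_t\mu}$.

Then there are at most $2^{A\mu}$ admissible $s$-tuples, and restricting the sum in \eqref{torus} to them changes it by $O(2^{-\mu})$.
\end{lemma}

\begin{proof}
The count is immediate. Sort the discarded terms by the first position $t$ at which admissibility fails, and by the preceding tuple. There are at most $2^{2n(A_1+\dots+A_{t-1})\mu}$ such tuples. For each of them we get a coefficient of modulus at most one, times the form in which $h_{j_1},\dots,h_{j_{t-1}}$ are characters and $h_{j_t}$ has lost its admissible Fourier coefficients. By Lemma \ref{unbounded} this is $O(2^{-c_0A_t\mu})$.
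\end{proof}

Finally, we will view $\Lambda_\delta$ as a trilinear form in the three blocks. For functions on $\T^D$ put $\langle G_1,G_2,G_3\rangle:=\int e(-\delta(z))G_1G_2G_3\,dz$ and
$$\|G\|_{(p)}:=\Big\|\Big(\int_{\T^3}|G(z+u_1v_1+u_2v_2+u_3v_3)|^2du\Big)^{1/2}\Big\|_{L^p(dz)}.$$
These norms increase with $p$, and $\|G\|_{(2)}=\|G\|_2$. A \emph{directional multiplier} is a Fourier multiplier on $\T^D$ whose symbol is bounded by one and depends on the frequency $\theta$ only through $\theta(v_1),\theta(v_2),\theta(v_3)$. For each $z$ it acts as a Fourier multiplier in $u$, so it is a contraction in all the norms $\|\cdot\|_{(p)}$.

Suppose that each $G_a$ is invariant under translations along $v_a$. The Loomis--Whitney inequality in $u$, followed by H\"older's inequality in $z$, gives
\begin{equation}\label{LW}
|\langle G_1,G_2,G_3\rangle|\le\prod_a\|G_a\|_{(s_a)}\quad\text{if }\frac1{s_1}+\frac1{s_2}+\frac1{s_3}=1.
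\end{equation}

\begin{lemma}\label{word}
Let $j_1,\dots,j_s$ enumerate a block, let $H_t$ be multiplication by $h_t\circ L_{j_t}$, and let $\Pi_t$ be directional multipliers. Then for $2\le q\le\infty$
$$\|\Pi_sH_s\cdots\Pi_1H_11\|_{(q)}\le\|h_1\|_2\prod_{t\ge2}\|h_t\|_q.$$
\end{lemma}

\begin{proof}
For $q=2$ this is Parseval's identity, because the forms in a block are independent. For $q=\infty$, note that $L_{j_1}$ does not vanish on all three $v_a$. Hence $H_11$ has $L^2(du)$ norm $\|h_1\|_2$ for every $z$. Each later step multiplies this norm by at most $\|h_t\|_\infty$. The general case follows by multilinear interpolation.
\end{proof}

\subsection{Sums of random frequencies}

Put $H:=2R+\max_a|\delta(v_a)|$. The important point in the next lemma is the exponent $2$ in (d).

\begin{lemma}\label{random}
Let $\nu$ be a symmetric probability measure on $\R$ supported on $N$ points, and let $r\ge2n$ be an integer. For each $\ell\in2^\Z$ there are a number $P_\ell\in[0,1]$, a symmetric set $G_\ell\subset\R$ and a set $U_\ell\subset\R$ such that
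\begin{itemize}
\item[(a)] $\sum_\ell P_\ell\lesssim r\log N$;
\item[(b)] no two points of $G_\ell$ satisfy $3\le\ell|\zeta-\zeta'|\le H$;
\item[(c)] $\nu(U_\ell)\lesssim P_\ell/r$;
\item[(d)] if $P_\ell\le1/10$, then
$$\nu^{\otimes n}\{(z_1,\dots,z_n):\ \text{all }z_i\notin U_\ell,\ z_1+\dots+z_n\notin G_\ell\}\lesssim r^{-2}.$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z_1,\dots,Z_r$ be independent with law $\nu$, and let $S$ be their sum. Call $\zeta\in\R$ \emph{central} at scale $\ell$ if
$$\Prob(\ell|S-\zeta|\le1)>\tfrac12\Prob(\ell|S-\zeta|\le H+1).$$
Two central points cannot satisfy $3\le\ell|\zeta-\zeta'|\le H$. Indeed, the two small intervals would be disjoint and contained in both large intervals, so each would have larger probability than the other.

Let $P_\ell$ be the probability that $S$ is not central at scale $\ell$. If $\zeta$ is not central, the mass of the interval around $\zeta$ at least doubles between the radii $1/\ell$ and $(H+1)/\ell$. So an atom $\zeta$ of $S$ fails to be central for at most $O(\log(1/\Prob(S=\zeta)))$ values of $\ell$. Averaging, we find that $\sum P_\ell$ is bounded by a constant times the entropy of $S$. This entropy is at most $r\log N$, which proves (a).

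Fix $\ell$. Let $Q(\zeta)$ be the probability that $\zeta+Z_{n+1}+\dots+Z_r$ is not central, and put $G_\ell:=\{Q<1/2\}$. This set is symmetric. Any two of its points have a common translate in which both are central, so (b) holds.

Let $E$ be the indicator of the event that $S$ is not central. Consider its Hoeffding decomposition $E=\sum_{J\subset\{1,\dots,r\}}E_J$, see \cite{ES}. The function $E_J$ depends only on $(Z_i)_{i\in J}$ and has mean zero in each of these variables. The $E_J$ are orthogonal, so by symmetry
$$\|E_J\|_2^2\le P_\ell\binom r{|J|}^{-1}.$$
Conditioning on $Z_1,\dots,Z_n$ gives
$$Q(Z_1+\dots+Z_n)=P_\ell+\sum_{i=1}^n\varphi(Z_i)+Q',$$
where $\varphi(Z_i)=E_{\{i\}}$ and $Q'$ is the sum of the $E_J$ with $J\subset\{1,\dots,n\}$, $|J|\ge2$. Thus $\|\varphi\|_{L^2(\nu)}^2\le P_\ell/r$ and $\|Q'\|_2^2\lesssim r^{-2}$.

Let $U_\ell$ be the set of atoms of $\nu$ at which $|\varphi|>1/(10n)$. Chebyshev's inequality gives (c). On the set in (d) we have $Q'\ge3/10$, so it also gives (d).
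\end{proof}

\subsection{Reduction to two light functions}

We begin the proof of Theorem \ref{core} by fixing the parameters. For $i\ne j$ choose $v_{ij}\in\Z^D$ with $L_j(v_{ij})=0\ne L_i(v_{ij})$, and put
$$W:=4+\max_{i\neq j}\Big(|\delta(v_{ij})|+3\sum_s|L_s(v_{ij})|\Big).$$
For $s=3,4$ let $\beta_s:=(\frac1s-\frac1q)/(\frac12-\frac1q)$, so that
\begin{equation}\label{convex}
\|G\|_{(s)}\le\|G\|_2^{\beta_s}\|G\|_{(q)}^{1-\beta_s}.
\end{equation}
Since $q>6$, we have $\beta_3>1/2$ and $\beta_4>1/4$. Hence
$$\vartheta:=\min\big(\tfrac14,\ \beta_3-\tfrac12,\ 2\beta_4-\tfrac12\big)>0.$$
Choose $0<\gamma\le1/4$ with $(1-2\gamma)(1+\vartheta)>1$. Next choose $\epsilon>0$ with
\begin{equation}\label{eps}
\epsilon(A+1)\le\min\Big(\frac\gamma{4n},\frac1{48nA}\Big).
\end{equation}
Finally, $\lambda_0$ will be a sufficiently large integer.

Each of the $n$ arrays comes with its own levels and its own sets of frequencies. From now on $\Xi_\mu$ denotes the union of $\{0\}$ and of all these sets up to level $\mu$. Then $\Xi_\mu$ increases with $\mu$, and $|\Xi_\mu|\lesssim2^{(2+\epsilon)\mu}$. A pair of level $\mu$ in the $j$-th array is \emph{stray} if it is not close to any point of $\Xi_\mu$. The stray pairs of level $\mu$ still obey the bound in (O2).

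Let $\Omega_\mu$ be the set of all numbers
$$-\sum_{s\ne i,j}\frac{L_s(v_{ij})}{L_i(v_{ij})}\,\xi_s,\qquad i\ne j,\ \xi_s\in\Xi_\mu,$$
and let $\Xi_\mu^*:=\Xi_\mu\cup\Omega_{\lfloor\mu/(3n)\rfloor}$. These sets also increase, and
$$|\Omega_\mu|\lesssim2^{3n\mu},\qquad|\Xi^*_\mu|\lesssim2^{(2+\epsilon)\mu}.$$

Now fix an integer $\lambda\ge\lambda_0$. It will be used for the scales with $|\Delta_\ell|$ about $2^{-\lambda}$. Put
$$\kappa:=(A+1)\lambda,\qquad r:=\lceil2^{(1-\gamma)\lambda}\rceil,\qquad\sigma:=2^{-(1-2\gamma)\lambda},$$
and define the weight
$$w:=\sum_{\mu\le\kappa}2^{-2\mu}1_{\Xi^*_\mu}.$$
Its total mass satisfies $1\le\|w\|\lesssim2^{\epsilon\kappa}\le2^{\gamma\lambda/(4n)}$.

Let $\mathcal A$ be the set of all numbers $\pm L_j(v_a)$; it contains $0$. Let $\nu$ be the law of $\alpha\xi$, where $\alpha$ is uniformly distributed in $\mathcal A$ and $\xi$ is independent of $\alpha$ with law $w/\|w\|$. Apply Lemma \ref{random} to $\nu$ and $r$. Since $\nu(\{0\})\gtrsim1$ and $\lambda_0$ is large, (c) shows that $0\notin U_\ell$.

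At scale $\ell$, a point $\xi\in\Xi_\kappa^*$ is \emph{light} if $\alpha\xi\in U_\ell$ for some $\alpha\in\mathcal A\setminus\{0\}$. By (c),
\begin{equation}\label{lightweight}
w(\text{light points})\lesssim\|w\|P_\ell/r.
\end{equation}
We sort the frequencies $m$ of $g_{j,\ell}$ into three classes, according to the level $\mu$ of $(\ell,m)$:
\begin{itemize}
\item $m$ is \emph{residual} if $\mu>\kappa$;
\item $m$ is \emph{heavy} if $\mu\le\kappa$ and $(\ell,m)$ is close to a point $\xi\in\Xi^*_\mu$ that is not light;
\item $m$ is \emph{light} otherwise.
\end{itemize}
Let $g_{j,\ell}^\flat$ be the part of the Fourier series of $g_{j,\ell}$ with light frequencies. Let $\rho_\ell$ be the sum of $|\widehat{g_{j,\ell}}(m)|^2$ over all $j$ and all stray pairs of scale $\ell$ and level at most $\kappa$.

If a pair of level $\mu\le\kappa$ is close to $\xi\in\Xi^*_\mu$, then (O1) gives
\begin{equation}\label{dominate}
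|\widehat{g_{j,\ell}}(m)|^2\le w(\xi).
\end{equation}
At most seven pairs of a given scale are close to a given point. A light frequency is stray or close to a light point of $\Xi_\mu$. Therefore
\begin{equation}\label{flat}
\|g^\flat_{j,\ell}\|_2^2\lesssim\rho_\ell+\|w\|P_\ell/r.
\end{equation}
By (O2) we have $\sum_\ell\rho_\ell\lesssim2^{\epsilon\kappa}$, and by (a) we have $\sum_\ell P_\ell\lesssim r\lambda$. Hence
\begin{equation}\label{flatsum}
\sum_\ell\|g^\flat_{j,\ell}\|_2^2\lesssim\lambda2^{\epsilon\kappa}.
\end{equation}

Call $\ell$ \emph{exceptional} for $\lambda$ if $P_\ell>1/10$ or $\rho_\ell>1/r$. The same two bounds give
\begin{equation}\label{exceptional}
\#\{\text{exceptional scales}\}\lesssim r(\lambda+2^{\epsilon\kappa})\lesssim2^{(1-\gamma/2)\lambda}.
\end{equation}

For the rest of this subsection $\ell$ is a fixed non-exceptional scale, and we drop it from $g_{j,\ell}$. By \eqref{flat}, $\|g_j^\flat\|_2^2\lesssim\sigma$. Let $\B_{ij}(h,h')$ be the value of $\Lambda_\delta$ with $h$ in position $i$, $h'$ in position $j$, and $g_s$ in every other position $s$.

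\begin{proposition}\label{twolight}
For a non-exceptional scale,
$$|\Delta_\ell|\lesssim\sum_{i\ne j}|\B_{ij}(g_i^\flat,g_j^\flat)|+\sigma^{1+\vartheta}.$$
\end{proposition}

For $a=1,2,3$ define functions on $\T^D$ by
$$F_a:=\prod_{j\in B_a}g_j\circ L_j,\qquad V_a:=\sum_{i\in B_a}(g_i^\flat\circ L_i)\prod_{j\in B_a\setminus\{i\}}g_j\circ L_j,$$
and put $Y_a:=F_a-V_a$. All three are invariant along $v_a$. Lemma \ref{word}, with the light function placed first, gives
\begin{equation}\label{qbounds}
\|F_a\|_{(q)}\le1,\qquad\|V_a\|_{(q)}\lesssim\sigma^{1/2},\qquad\|Y_a\|_{(q)}\lesssim1.
\end{equation}
Their frequencies $\theta=\sum_{j\in B_a}m_jL_j$ correspond bijectively to tuples $(m_j)_{j\in B_a}$. The Fourier coefficient of $Y_a$ at $\theta$ is
\begin{equation}\label{Ycoef}
\big(1-\#\{j\in B_a:m_j\text{ is light}\}\big)\prod_{j\in B_a}\widehat{g_j}(m_j).
\end{equation}

Call an integer \emph{regular} if it is within distance $R$ of $\ell G_\ell$. By \eqref{far}, the symmetry of $G_\ell$ and (b), two regular integers cannot add up to any $\delta(v_c)$. Let $\chi_a$ be the directional multiplier whose symbol is $0$ if $\theta(v_c)$ is regular for both $c\ne a$, and $1$ otherwise.

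Suppose that $\theta_1+\theta_2+\theta_3=\delta$, with $\theta_a$ coming from the block $B_a$. For $\{a,b,c\}=\{1,2,3\}$ we have $\theta_a(v_c)+\theta_b(v_c)=\delta(v_c)$, so $\chi_a(\theta_a)=1$ or $\chi_b(\theta_b)=1$. In other words,
\begin{equation}\label{two}
\text{at least two of }\chi_1(\theta_1),\ \chi_2(\theta_2),\ \chi_3(\theta_3)\text{ equal }1.
\end{equation}

\begin{lemma}\label{small}
Let $c\ne a$, and let $\Pi$ be the directional multiplier that restricts $\theta(v_c)$ to a set of at most $2^{2A\lambda}$ integers. Then $\|\chi_a\Pi Y_a\|_2\lesssim\sigma$.
\end{lemma}

\begin{proof}
We sum the squares of the coefficients \eqref{Ycoef}. Tuples with exactly one light entry contribute nothing. Tuples with at least two light entries contribute $O(\sigma^2)$.

Consider the tuples with a residual entry $m_j$. Since $L_j(v_c)\ne0$, the multiplier $\Pi$ leaves at most $2^{2A\lambda}$ values of $m_j$ once the other entries are fixed. By (O1) these tuples contribute $O(2^{2A\lambda-2\kappa})=O(2^{-2\lambda})=O(\sigma^2)$.

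There remain the tuples with only heavy entries and with $\chi_a(\theta)=1$. For each entry choose a point $\xi_j$ as in the definition of heavy. For some $b\ne a$ the integer $\theta(v_b)$ is not regular. It lies within $R$ of $\ell\sum_{j\in B_a}L_j(v_b)\xi_j$, so
$$\sum_{j\in B_a}L_j(v_b)\xi_j\notin G_\ell.$$
None of the summands lies in $U_\ell$. Thus the tuple of summands, padded with zeros to length $n$, belongs to the set in Lemma \ref{random}(d). Its $\nu^{\otimes n}$ measure is $\gtrsim\|w\|^{-n}\prod_jw(\xi_j)$. For fixed $b$ it determines the $\xi_j$, and so it arises from at most $7^n$ tuples $(m_j)$. By \eqref{dominate} and (d), the total contribution is $O(\|w\|^nr^{-2})=O(\sigma^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{twolight}]
Substitute $F_a=Y_a+V_a$ in $\Delta_\ell=\langle F_1,F_2,F_3\rangle$. With $\{a,b,c\}=\{1,2,3\}$ we get
$$\Delta_\ell=\sum_c\langle V_a,V_b,F_c\rangle-2\langle V_1,V_2,V_3\rangle+\sum_c\langle Y_a,Y_b,V_c\rangle+\langle Y_1,Y_2,Y_3\rangle.$$
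The first sum consists of terms $\B_{ij}(g_i^\flat,g_j^\flat)$. The second term is $O(\sigma^{3/2})$ by \eqref{LW} and \eqref{qbounds}. It remains to bound $\langle Y_a,Y_b,V_c\rangle$ and $\langle Y_a,Y_b,Y_c\rangle$.

In both cases we first restrict the frequencies of $Y_a$. A plain truncation of each $g_j$ could destroy the bound in $\|\cdot\|_{(q)}$, so we restrict partial sums instead. Enumerate $B_a$ as $j_1,\dots,j_s$, put $\alpha_t:=L_{j_t}(v_c)\ne0$, and let
$$\Sigma_t:=\{m:|\widehat{g_{j_t}}(m)|>2^{-2A_t\lambda}\},\qquad\Theta_t:=\alpha_1\Sigma_1+\dots+\alpha_t\Sigma_t.$$
Declare a tuple admissible if
$$\alpha_1m_{j_1}+\dots+\alpha_tm_{j_t}\in\Theta_t$$
for each $t$ up to its length. An admissible tuple of length $t-1$ has at most $|\Theta_t|\le2^{4(A_1+\dots+A_t)\lambda}$ admissible continuations, and these include all of $\Sigma_t$. Write $\widetilde F_a,\widetilde V_a,\widetilde Y_a$ for the restrictions of the three Fourier series to admissible tuples.

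Each of our two expressions expands into $O(1)$ forms $\Lambda_\delta$ with at most three light functions. Lemma \ref{truncation}, with $\mu=2\lambda$, shows that replacing $Y_a$ by $\widetilde Y_a$ costs $O(2^{-2\lambda})=O(\sigma^2)$. It also shows that $\widetilde Y_a$ has at most $2^{2A\lambda}$ frequencies.

The function $\widetilde F_a$ has the form considered in Lemma \ref{word}, with $\Pi_t$ restricting $\theta(v_c)$ to $\Theta_t$. Using also Parseval's identity and Lemma \ref{small}, we obtain
\begin{equation}\label{tilde}
\|\widetilde F_a\|_{(q)}\le1,\quad\|\widetilde V_a\|_2\lesssim\sigma^{1/2},\quad\|\widetilde Y_a\|_2\lesssim1,\quad\|\chi_a\widetilde Y_a\|_2\lesssim\sigma.
\end{equation}

Only those frequencies $\theta_b$ of $Y_b$ contribute for which $\theta_b(v_c)=\delta(v_c)-\theta_a(v_c)$, with $\theta_a$ a frequency of $\widetilde Y_a$. So we may replace $Y_b$ by $Y_b':=\Pi Y_b$, with $\Pi$ as in Lemma \ref{small}. Likewise we may replace $Y_c$ by a function $Y_c'$, restricting $\theta_c(v_b)$. By \eqref{qbounds}, Lemma \ref{small} and \eqref{convex},
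\begin{equation}\label{prime}
\|Y_b'\|_{(q)}\lesssim1,\qquad\|\chi_bY_b'\|_{(3)}\lesssim\sigma^{\beta_3},\qquad\|\chi_bY_b'\|_{(4)}\lesssim\sigma^{\beta_4},
\end{equation}
and the same bounds hold for $Y_c'$ with $\chi_c$.

By \eqref{two},
$$\langle\widetilde Y_a,Y_b',V_c\rangle=\langle\chi_a\widetilde Y_a,Y_b',V_c\rangle+\langle(1-\chi_a)\widetilde Y_a,\chi_bY_b',V_c\rangle.$$
Apply \eqref{LW} to these two terms with the exponents $(2,4,4)$ and $(2,3,6)$ respectively. By \eqref{qbounds}, \eqref{tilde} and \eqref{prime}, the result is $O(\sigma^{3/2}+\sigma^{\beta_3+1/2})$.

Again by \eqref{two},
\begin{align*}
\langle\widetilde Y_a,Y_b',Y_c'\rangle={}&\langle\chi_a\widetilde Y_a,\chi_bY_b',Y_c'\rangle+\langle\chi_a\widetilde Y_a,(1-\chi_b)Y_b',\chi_cY_c'\rangle\\
&+\langle(1-\chi_a)\widetilde F_a,\chi_bY_b',\chi_cY_c'\rangle-\langle(1-\chi_a)\widetilde V_a,\chi_bY_b',\chi_cY_c'\rangle.
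\end{align*}
Use the exponents $(3,3,3)$ for the third term and $(2,4,4)$ for the others. The result is $O(\sigma^{1+\beta_4}+\sigma^{2\beta_3}+\sigma^{1/2+2\beta_4})$. All the exponents we obtained are at least $1+\vartheta$.
\end{proof}

\subsection{Summing over the scales}

We now finish the proof of Theorem \ref{core}. By \eqref{BL}, $|\Delta_\ell|\le1$. If $\Delta_\ell\ne0$, let $\lambda(\ell)$ be the least integer $\lambda\ge\lambda_0$ with $|\Delta_\ell|>2^{-\lambda}$. Then $|\Delta_\ell|\le2^{\lambda_0}2^{-\lambda(\ell)}$. By \eqref{exceptional}, the scales $\ell$ which are exceptional for $\lambda(\ell)$ contribute in total
$$\lesssim\sum_\lambda2^{-\gamma\lambda/2}\lesssim1.$$

Let $\ell$ be one of the remaining scales, and define its light frequencies using $\lambda=\lambda(\ell)$. By the choice of $\gamma$, for large $\lambda_0$ the error in Proposition \ref{twolight} is at most $|\Delta_\ell|/2$. So it is enough to show that, for fixed $i\ne j$,
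\begin{equation}\label{goal}
\sum_\ell|\B_{ij}(g^\flat_{i,\ell},g^\flat_{j,\ell})|\lesssim1,
\end{equation}
where the sum is over the remaining scales.

For large $\lambda_0$, both $\rho_\ell$ and the weight in \eqref{lightweight} are smaller than $2^{-\lambda/4}$. In view of (O1) and the definition of $w$, this has two consequences for $\mu\le\lambda/8$:
\begin{itemize}
\item[(F1)] no point of $\Xi_\mu^*$ is light;
\item[(F2)] if $|\widehat{g_{s,\ell}}(m)|>2^{-\mu}$, then $(\ell,m)$ is close to a point of $\Xi_\mu$.
\end{itemize}

Enumerate the indices other than $i,j$ as $j_1,\dots,j_{n-2}$. Let $\B^\mu$ be obtained from $\B_{ij}$ by keeping only those Fourier coefficients of $g_{j_t,\ell}$ whose modulus exceeds $2^{-A_t\mu}$. Then $\B^0=0$, and Lemma \ref{truncation} gives
$$|\B_{ij}(h,h')-\B^\mu(h,h')|\lesssim2^{-\mu}\|h\|_2\|h'\|_2.$$

Let $\mu\le\mu_0(\lambda):=\lfloor\lambda/(24nA)\rfloor$. Evaluate the equation $\sum m_sL_s=\delta$ at $v_{ij}$ and at $v_{ji}$, and use (F2). By the definitions of $W$ and $\Omega_{A\mu}$, the forms $\B^\mu$ and $\B^{\mu-1}$ involve only those Fourier coefficients of $h$ and $h'$ with frequencies in
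$$S_{\mu,\ell}:=\{m:|m-\ell\omega|\le W\text{ for some }\omega\in\Omega_{A\mu}\}.$$
Telescoping, we obtain
\begin{equation}\label{telescope}
|\B_{ij}(g^\flat_{i,\ell},g^\flat_{j,\ell})|\lesssim\sum_{s\in\{i,j\}}\Big(2^{-\mu_0(\lambda)}\|g^\flat_{s,\ell}\|_2^2+\sum_{1\le\mu\le\mu_0(\lambda)}2^{-\mu}\sum_{m\in S_{\mu,\ell}}|\widehat{g^\flat_{s,\ell}}(m)|^2\Big).
\end{equation}
By \eqref{flatsum} and \eqref{eps}, the first term in the parentheses contributes
$$\lesssim\sum_\lambda\lambda2^{\epsilon(A+1)\lambda-\lambda/(24nA)}\lesssim1$$
to \eqref{goal}.

For the second term, fix $\mu$ and $s$, and put $\mu_1:=3nA\mu$. We sum over all remaining scales with $\mu\le\mu_0(\lambda(\ell))$. For these scales $\mu_1\le\lambda(\ell)/8$, so by (F1) no point of $\Xi^*_{\mu_1}$ is light. Consider a light frequency $m\in S_{\mu,\ell}$ of level $\mu'$.

If $\mu'\le\mu_1$, then $(\ell,m)$ must be stray, since otherwise $m$ would be heavy. By (O2), all such pairs together contribute $O(2^{\epsilon\mu_1})$.

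If $\mu'>\mu_1$, then $\Omega_{A\mu}\subset\Xi^*_{\mu_1}\subset\Xi^*_{\mu'}$. Since $m$ is not heavy, $(\ell,m)$ is not close to any point of $\Omega_{A\mu}$. Hence $3<|m-\ell\omega|\le W$ for some $\omega\in\Omega_{A\mu}$. By (O3), all such pairs together contribute at most
$$|\Omega_{A\mu}|\sum_{\mu'>\mu_1}2^{-\mu'}\lesssim1.$$

So the second term in \eqref{telescope} contributes $\lesssim\sum_\mu2^{-\mu+3nA\epsilon\mu}\lesssim1$, again by \eqref{eps}. This proves \eqref{goal} and Theorem \ref{core}.

\section{Proof of Theorem \ref{model}}\label{sec:end}

Choose $6<q<\min_jp_j$, and take $\epsilon$ and $W$ from Theorem \ref{core}. Write
$$\mathcal S(x):=\sum_{I\in\mathcal I}|\Delta_I|1_I(x).$$
We suppress the fixed powers of $1+|y|$ that come from \eqref{local} and Section \ref{sec:trees}. By \eqref{local} and \eqref{BL}, each $\Delta_I$ depends continuously on $f_j\in L^{p_j}$. In proving a weak type bound we may therefore assume that each $\widehat{f_j}$ has compact support, and that $\|f_j\|_{p_j}=1$.

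Let $\alpha>0$ and $\alpha_j:=\alpha^{p/p_j}$, so that $\prod_j\alpha_j=\alpha$. Apply Proposition \ref{pointwise} to each function $f_j/\alpha_j$. Remove the resulting exceptional sets, together with the sets $\{M_qf_j>\alpha_j\}$. Their total measure is
$$\lesssim\sum_j\alpha_j^{-p_j}\lesssim\alpha^{-p}.$$

Let $x$ be any other point. For a sufficiently large constant $C$, the trigonometric polynomials $g_{j,I}/(C\alpha_j)$, with $x\in I\in\mathcal I$, have $L^q$ norm at most one by \eqref{local}. Their Fourier coefficients form organized arrays. Theorem \ref{core} gives $\mathcal S(x)\lesssim\alpha$. We have shown that
$$\|\mathcal S\|_{p,\infty}\lesssim\prod_j\|f_j\|_{p_j}.$$

This holds, uniformly in $\mathcal I$, for all $(1/p_1,\dots,1/p_n)$ in the open cube $(0,1/6)^n$. Since $\mathcal S$ is sublinear in each $f_j$, the multilinear Marcinkiewicz interpolation theorem \cite{GLLZ} gives the strong type bound throughout the cube. This proves Theorem \ref{model}, and with it Theorems \ref{main}, \ref{precise} and \ref{kernel}.

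\end{document}
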